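\documentclass[11pt]{amsart}
\usepackage[margin=2.54cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathrm C}
\newcommand{\V}{\mathrm V}
\newcommand{\Z}{\mathrm Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\cT}{\mathcal T}
\newcommand{\fx}{\mathrm{fix}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Alt}{\mathrm{Alt}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Mult}{\mathrm{Mult}}

\begin{document}

\title{The growth exponent of the fixity of arc-transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20B25, 05C25}
\keywords{fixity, arc-transitive graph, locally quasiprimitive, Weiss conjecture}

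\begin{abstract}
For every $d\ge3$, we show that the largest number of vertices fixed by a non-trivial automorphism of a connected $2$-arc-transitive graph of valence $d$ with at most $n$ vertices is $n^{1-1/(2d-2)+o(1)}$. The same formula holds for arc-transitive groups with an arbitrary quasiprimitive local action, which need not be graph-restrictive. For every other local action, a positive proportion of the vertices can be fixed. We also prove that vertex-stabilisers in the locally quasiprimitive case have order $n^{o(1)}$.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a permutation group on a finite set $\Omega$, and write $\Fix_\Omega(g)$ for the set of points fixed by $g\in X$. The \emph{fixity} of $X$ is
$$\fx_\Omega(X):=\max\{|\Fix_\Omega(g)| : 1\ne g\in X\},$$
and its \emph{relative fixity} is $\fx_\Omega(X)/|\Omega|$. Primitive groups of large fixity are well understood \cite{GM,LS}. Our concern is with groups acting on graphs, where the assumption is placed on the action of a vertex-stabiliser on the neighbours of the vertex.

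We call $(\Gamma,X)$ a \emph{locally-$L$ pair} if $\Gamma$ is a finite connected simple graph, $X\le\Aut(\Gamma)$ is arc-transitive, and the stabiliser $X_v$ induces the permutation group $L$ on the neighbourhood $\Gamma(v)$. The pair is \emph{locally quasiprimitive} if every non-trivial normal subgroup of $L$ is transitive. The fixity of the pair is that of $X$ on the vertex-set $\V(\Gamma)$. The group $L$ is \emph{graph-restrictive} if $|X_v|$ is bounded over all locally-$L$ pairs. Open conjectures of Weiss \cite{Weiss} and Praeger \cite{Praeger} predict this for all primitive and all quasiprimitive groups, respectively.

Lehner, Poto\v cnik and Spiga \cite[Theorem 9]{LPS} proved that if $L$ is both quasiprimitive and graph-restrictive, then the relative fixity of locally-$L$ pairs tends to $0$ as the number $n$ of vertices grows. The estimates in their proof give the rate $O(\log\log\log n/\log\log n)$. We remove the second hypothesis, obtain a power saving, and find the best possible exponent. Let $F_d(n)$ be the largest fixity of a locally quasiprimitive pair of valence $d$ with at most $n$ vertices.

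\begin{theorem}\label{thm:main}
For every fixed $d\ge3$,
$$F_d(n)=n^{1-\frac1{2d-2}+o(1)}\qquad\text{as } n\to\infty.$$
The same formula holds if only $3$-arc-transitive locally-$\Sym(d)$ pairs are considered.
\end{theorem}

The formula therefore also holds for $2$-arc-transitive graphs of valence $d$, and for arc-transitive graphs of prime valence $d$. For cubic arc-transitive graphs it reads $n^{3/4+o(1)}$. Complete graphs show that the valence has to be fixed. The remaining hypothesis on the local action is also necessary.

\begin{corollary}\label{cor:iff}
Let $L$ be a transitive permutation group of degree at least $3$. The relative fixity of locally-$L$ pairs tends to $0$ as the number of vertices grows if and only if $L$ is quasiprimitive.
\end{corollary}

Our substitute for graph-restrictiveness is the following weak form of the conjectures of Weiss and Praeger.

\begin{theorem}\label{thm:stab}
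For every $d\ge3$ and $\varepsilon>0$ there is a constant $c$ such that $|X_v|\le c\,|\V(\Gamma)|^\varepsilon$ for every locally quasiprimitive pair $(\Gamma,X)$ of valence $d$.
\end{theorem}

The upper bounds in both theorems depend on the classification of finite simple groups. We do not determine the size of the $o(1)$ term in Theorem~\ref{thm:main}.

For small valence, Poto\v cnik and Spiga \cite{PS} showed that cubic vertex-transitive graphs and tetravalent vertex- and edge-transitive graphs have relative fixity at most $1/3$, apart from explicit exceptions. Barbieri, Grazian and Spiga \cite{BGS} proved the analogue for edges. We are not aware of an earlier bound of the form $n^{1-\delta}$, even for cubic arc-transitive graphs. The closest result to Theorem~\ref{thm:stab} known to us is that of Praeger, Pyber, Spiga and Szab\'o \cite{PPSS}, who bound $|X_v|$ when the composition factors of $X$ have bounded rank. From \cite{LPS} we take the plan of showing that the conjugacy class of an automorphism is large, the main difficulty being the centre of the group generated by its conjugates.

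Throughout, $X_v^{[j]}$ is the pointwise stabiliser of the ball of radius $j$ about $v$, and $X_{uv}^{[1]}=X_u^{[1]}\cap X_v^{[1]}$ for adjacent $u,v$. We write $g^Y$, $\C_Y(g)$, $\Z(Y)$ and $Y'$ for a conjugacy class, a centraliser, the centre and the derived subgroup. The largest normal $p$-subgroup of $Y$ is $O_p(Y)$, and $\Mult(T)$ is the Schur multiplier of $T$. Modules are finite right modules, and logarithms are to base $2$.

\section{Auxiliary results}

Our first aim is to bound the order of a finite group $Y=\langle g_1,\dots,g_k\rangle$ in terms of the class sizes of its generators. Repetitions among the $g_i$ are allowed. An \emph{obstruction} for the tuple $(g_1,\dots,g_k)$ is a triple $(M,V,\beta)$ such that, for some prime $p$:
\begin{itemize}
\item $M$ is an $\FF_pY$-module with $M=M(g_1-1)\oplus\dots\oplus M(g_k-1)$;
\item $V$ is an irreducible quotient of $M$;
\item $\beta$ is a non-zero $Y$-invariant alternating bilinear form on $V$, and $\beta(x,xg_i)=0$ for all $x\in V$ and all $i$ with $g_i^2=1$.
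\end{itemize}
Note that $Y$ then acts non-trivially on $V$, that $\beta$ is non-degenerate, and that an element occurring twice in the tuple acts trivially on $M$.

Let $\mu(Y)$ be the product of the numbers $|\Mult(T)|$, one for each non-abelian factor $T^l$ ($T$ simple) in a chief series of $Y$. The next lemma is in the spirit of the bounds for $|Y'|$ in \cite{SS}. In its proof, $N$ is a quasi-minimal normal subgroup in the sense of Nikolov and Segal \cite{NS}, and $M$ is a variant of constructions of Scott \cite{Scott} and of Dettweiler and Reiter \cite{DR}.

\begin{lemma}\label{lem:class}
If a generating tuple $(g_1,\dots,g_k)$ of a finite group $Y$ has no obstruction, then
$$|Y'|\le\mu(Y)\prod_{i=1}^k|g_i^Y|.$$
\end{lemma}

\begin{proof}
We use induction on $|Y|$, noting that the hypothesis passes to quotients. We may assume that $Y$ is non-abelian. Put $Z=\Z(Y)$ and $Z_i=\{z\in Z: g_iz\in g_i^Y\}$. Then $Z_i$ is a subgroup of $Z\cap Y'$, and $g_i^Y$ is a union of cosets of $Z_i$. Factoring out $Z_i$ divides both $|Y'|$ and $|g_i^Y|$ by $|Z_i|$, leaves $\mu$ unchanged, and does not enlarge the other classes. So we may assume that every $Z_i$ is trivial, that is,
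\begin{equation}\label{eq:central}
[x,g_i]\in Z\ \Longrightarrow\ [x,g_i]=1\qquad(x\in Y,\ 1\le i\le k).
\end{equation}
In particular, $Y/Z$ has trivial centre.

Let $N_0/Z$ be a minimal normal subgroup of $Y/Z$ and put $N=[N_0,Y]$. Then $N_0=NZ$, so $N=[N,Y]\le Y'$, and $V=N/(N\cap Z)$ is a non-central chief factor of $Y$. By \eqref{eq:central} we have $|N:\C_N(g_i)|=|V:\C_V(g_i)|$, and hence $|g_i^Y|\ge|(g_iN)^{Y/N}|\,|V:\C_V(g_i)|$. Put $P=\prod_i|V:\C_V(g_i)|$. By induction applied to $Y/N$, it suffices to prove that $|N|\le|\Mult(T)|\,P$ if $V\cong T^l$ is non-abelian, and that $|N|\le P$ if $V$ is abelian.

Suppose that $V\cong T^l$ is non-abelian. The subgroups $\C_V(g_i)$ intersect trivially, so $|V|\le P$. From $N=N'(N\cap Z)$ we get $N=[N,Y]\le N'$. Thus $N$ is a central product of $l$ quasisimple groups whose centres generate $N\cap Z$. These centres are conjugate in $Y$ and central in $Y$, so they coincide. Hence $|N\cap Z|\le|\Mult(T)|$, as required.

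Suppose now that $V$ is an irreducible $\FF_pY$-module, and let $E$ be the field $\mathrm{End}_Y(V)$. Commutation induces a $Y$-invariant bi-additive map $V\times V\to N'\le Z$, so $N'$ is an elementary abelian $p$-group. Composing this map with the elements of $\Hom(N',\FF_p)$ embeds $\Hom(N',\FF_p)$ in the space $\Hom_Y(V,V^*)$ of invariant bilinear forms. Therefore $|N'|\le|E|$.

Let $M$ be the external direct sum of the $E$-spaces $V(g_i-1)$, with inclusions $\iota_i\colon V(g_i-1)\to M$. Then $|M|=P$, and the summation map $\sigma\colon M\to V$ is surjective. Put $\tilde V=N/N'$. By \eqref{eq:central}, the projection $\tilde V\to V$ maps $\tilde V(g_i-1)$ isomorphically onto $V(g_i-1)$. The inverses of these isomorphisms combine to give a homomorphism $\varphi\colon M\to\tilde V$ lifting $\sigma$. It is surjective because $N=[N,Y]$. So we are done if $N'=1$, and we assume that $N'\ne1$.

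Define $E$-linear maps $\hat g_i$ on $M$ by
$$x\hat g_i=x+\iota_i\bigl(\sigma(x)(g_i-1)\bigr).$$
Then $\varphi(x\hat g_i)=\varphi(x)g_i$ and $\sigma(x\hat g_i)=\sigma(x)g_i$. As $\hat g_i$ is the identity on $\ker\sigma$, it is invertible. Suppose that some group word $w$ satisfies $w(g_1,\dots,g_k)=1$ but $\hat w:=w(\hat g_1,\dots,\hat g_k)\ne1$. Then $M(\hat w-1)$ is a non-zero $E$-subspace contained in $\ker\varphi$, and so
$$|N|=|N'|\,|\tilde V|\le|E|\cdot|M|/|E|=P.$$

It remains to show that such a word exists. If not, then $g_i\mapsto\hat g_i$ makes $M$ an $\FF_pY$-module with quotient $V$, and $M(g_i-1)$ is its $i$th summand. Choose $0\ne\lambda\in\Hom(N',\FF_p)$, and let $\beta$ be the non-zero invariant alternating form on $V$ induced by $\lambda([x,y])$. If $g_i^2=1$ and $x\in N$, then $g_i$ centralises $xx^{g_i}$ modulo $Z$, and hence centralises it by \eqref{eq:central}. This says that $xx^{g_i}=x^{g_i}x$. Thus $(M,V,\beta)$ is an obstruction, a contradiction.
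\end{proof}

\begin{corollary}\label{cor:class}
For every $k$ and $\varepsilon>0$ there is a constant $c$ such that, under the hypothesis of Lemma~\ref{lem:class}, $|Y'|\le c\,|Y|^\varepsilon\prod_i|g_i^Y|$.
\end{corollary}

\begin{proof}
By the list of Schur multipliers \cite[Theorem 5.1.4]{KL}, we have $|\Mult(T)|\le|T^l|^\varepsilon$ for all but finitely many of the groups $T^l$. Distinct non-abelian factors of a chief series have distinct centralisers in $Y$. The centraliser of a factor isomorphic to $T^l$ is the kernel of a homomorphism $Y\to\Aut(T^l)$, so there are at most $|\Aut(T^l)|^k$ such factors. Hence $\mu(Y)\le c|Y|^\varepsilon$.
\end{proof}

We shall exclude obstructions in two ways. The first uses relations of Temperley--Lieb type.

\begin{lemma}\label{lem:TL}
Let $y_1,\dots,y_{2m}$ be linear maps with $y_i^2=1$ which generate an irreducible group on a vector space $V$. Suppose that they preserve a non-zero alternating form $\beta$, and that $\beta(x,xy_i)=0$ for all $x$ and $i$. Put $a_i=y_i-1$, and assume that
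$$a_ia_j=0\ \text{ if }|i-j|\ge2,\qquad a_ia_ja_i=a_i\ \text{ if }|i-j|=1\text{ and }\{i,j\}\ne\{m,m+1\}.$$
Then $y_i=1$ for all $i$.
\end{lemma}

\begin{proof}
Each $a_i$ is self-adjoint, and satisfies $a_i^2=-2a_i$ and $\beta(xa_i,x)=0$. Put $a=a_m$ and $b=a_{m+1}$.

We claim that every word in the $a_i$ which begins and ends with $a$ is a scalar multiple of some $a(ba)^r$. If two consecutive indices are equal, the word can be shortened, and if they differ by at least $2$, it is zero. Otherwise the indices form a closed walk on the path $1,\dots,2m$. If this walk leaves $\{m,m+1\}$, then at an index $j$ farthest from $\{m,m+1\}$ we find a subword $a_ia_ja_i$ which can be replaced by $a_i$. The claim follows by induction on the length.

Now $a(ba)^r=wcw^*$, where $c\in\{a,b\}$ and $w^*$ is the reverse of the word $w$. Thus $\beta(xa(ba)^r,x)=\beta(xwc,xw)=0$. By the claim, $\beta(xaz,xa)=\beta(xaza,x)=0$ for every word $z$. If $xa\ne0$, then the vectors $xaz$ span $V$, so $xa$ lies in the radical of $\beta$, which is zero. Hence $a=0$, and likewise $b=0$. The relations $a_i=a_ia_ja_i$ now give $a_i=0$ for all $i$.
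\end{proof}

The second way is to repeat a set of generators whose normal closure is the whole group. The next lemma controls the number of repetitions.

\begin{lemma}\label{lem:gen}
Let a finite group $H$ act on a set of size $d\ge3$, and let $g\in H$ be an element of prime order with $\langle g^H\rangle$ transitive. Then there are $g_1=g,g_2,\dots,g_s\in g^H$, with $s\le d-1$, and a set $J\subseteq\{1,\dots,s\}$ such that $A=\langle g_1,\dots,g_s\rangle$ is transitive, $A=\langle g_j^A:j\in J\rangle$, and the following hold.
\begin{enumerate}
\item[(a)] If $g$ induces a transposition, then $J=\{1\}$.
\item[(b)] Otherwise $s+|J|\le d-1$, unless $d=4$ and $g$ induces a double transposition.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with $A=\langle g\rangle$ and $J=\{1\}$, and enlarge $A$ in steps. Given a non-empty proper $A$-invariant set $\Delta$, choose $y\in g^H$ with $\Delta^y\ne\Delta$ so that $A_1=\langle A,y\rangle$ is as small as possible, and append $y$ to the list. Let $N$ be the normal closure of $A$ in $A_1$. If $N$ does not preserve $\Delta$, then neither does some $A_1$-conjugate of an earlier generator, so $N=A_1$ by minimality. We then leave $J$ unchanged and call the step \emph{cheap}. If $N$ preserves $\Delta$, we add the index of $y$ to $J$ and call the step \emph{expensive}. In both cases the generators indexed by $J$ have normal closure $A_1$ in $A_1$.

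Let $r$ be the order of $g$. Begin with a $\langle g\rangle$-orbit $\Delta$ of length $r$, and after each step replace $\Delta$ by the orbit containing it, until the group is transitive. A cheap step increases $|\Delta|$. In an expensive step $\Delta$ is an $N$-orbit, so $\Delta^y\cap\Delta=\emptyset$ and $|\Delta|$ at least doubles. This is impossible if $y$ induces a transposition, which proves (a). The number $e=|\Delta|-s-|J|$ starts at $r-2\ge0$ and never decreases. Hence $s+|J|\le d$ at the end, and in particular $s\le d-1$.

Suppose that $g$ does not induce a transposition and that $e=0$ at the end. Then $r=2$. Each step after the first starts with $|\Delta|\ge3$, so it is cheap and adds a single point, which $g$ must fix. The support $\Sigma$ of $g$ therefore lies in the orbit $\Delta_1$ obtained in the first step, and $|\Delta_1|\le4$ since $e=0$. Thus $g$ induces a double transposition and $\Sigma=\Delta_1$.

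If $d\ge5$, start again, and perform the first step with respect to $\Sigma$. Choose $\alpha\in\Sigma$ with $\alpha^y\notin\Sigma$, and continue as before from the $\langle g,y\rangle$-orbit $\Delta_1$ of $\alpha$. This orbit contains the three points $\alpha,\alpha^g,\alpha^y$. If the step was expensive, then $g^y$ preserves $\Sigma$, so $\alpha^{gy}=\alpha^{yg^y}\notin\Sigma$ is a fourth point. Hence $e\ge0$ after the first step. Since now $\Delta_1\ne\Sigma$, the previous paragraph shows that $e>0$ at the end.
\end{proof}

The last lemma of this section is needed for Theorem~\ref{thm:stab}.

\begin{lemma}\label{lem:chain}
For every $\delta>0$ there is a constant $c$ with the following property. Let $R_1\ge\dots\ge R_t\ne1$ be $p$-subgroups of a non-abelian finite simple group $T$ such that, for each $i<t$, the normalisers of $R_i$ and $R_{i+1}$ generate $T$. Then $t\le\delta\log|T|+c$.
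\end{lemma}

\begin{proof}
The subgroups $R_i$ and $\C_T(R_i)$ are non-trivial and proper. As $T$ is simple, the hypothesis gives $R_i\ne R_{i+1}$ and $\C_T(R_i)\ne\C_T(R_{i+1})$. In particular, $p^t$ divides $|T|$. If the lemma fails, there is a sequence of examples with $t\to\infty$ and $t>\delta\log|T|$. By the classification, we may assume that one of the following holds along the whole sequence.

\emph{$T=\Alt(m)$ with $m\to\infty$.} Then $p^t$ divides $m!$, so $t\le m=o(\log|T|)$.

\emph{$T$ is of Lie type and of bounded rank.} Then $T$ embeds in $\GL_m(\FF)$ for some field $\FF$ and bounded $m$. The centralisers of the $R_i$ in the matrix algebra form a strictly increasing chain of subspaces, so $t\le m^2$.

\emph{$T$ is classical of dimension $m\to\infty$.} Then $T$ is the quotient of an irreducible group $\hat T\le\GL_m(q)$ by its scalars, and $\log|T|$ is at least a positive constant times $m^2\log q$. If $p\nmid q$, then $p$-subgroups of $\GL_m(q)$ are completely reducible and so have order at most $q^{2m}$ by \cite{Wolf}. Hence $t\le2m\log q$. If $p\mid q$, let $U_i$ be the fixed space of the unique Sylow $p$-subgroup of the preimage of $R_i$ in $\hat T$. It is non-zero, proper, and invariant under the preimage of the normaliser of $R_i$. Irreducibility gives $U_i<U_{i+1}$, so $t\le m$. Either way $t=o(\log|T|)$.

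Each case is a contradiction.
\end{proof}

\section{Application to arc-transitive graphs}

We now prove Theorem~\ref{thm:stab} and the upper bound in Theorem~\ref{thm:main}, which we state separately.

\begin{theorem}\label{thm:upper}
For every $d\ge3$ and $\varepsilon>0$ there is a constant $c$ such that, if $(\Gamma,X)$ is a locally quasiprimitive pair of valence $d$ with $n$ vertices and $1\ne g\in X$, then
$$|\Fix_{\V(\Gamma)}(g)|\le c\,n^{1-\frac1{2d-2}+\varepsilon}.$$
\end{theorem}

For the whole section, fix such a pair, an arc $(u,v)$, and an element $\tau\in X$ interchanging $u$ and $v$.

\begin{remark}\label{rem:known}
We use two known results on stabilisers. The first is the Thompson--Wielandt theorem for locally quasiprimitive pairs: $X_{uv}^{[1]}$ is a $p$-group for some prime $p$ (see \cite{vanBon} or \cite[Corollary 3]{Spiga}).

The second is part of the local theory of $2$-arc-transitive graphs \cite{WeissBN,Weiss}; the stabilisers for valence $3$, $4$ and $5$ are listed in \cite{DM}, \cite{Pot} and \cite{GF}. If the pair is locally-$\Sym(d)$ and $X_{uv}^{[1]}\ne1$, then $X$ is $4$-arc-transitive and one of the following holds:
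\begin{itemize}
\item $d=3$, and $X_v\cong\Sym(4)$ or $\Sym(4)\times C_2$;
\item $d=4$, $X_{uv}^{[1]}$ is a $3$-group, and $X_v/O_3(X_v)\cong\GL_2(3)$;
\item $d=5$, and $X_v/O_2(X_v)$ embeds in $\Gamma\mathrm L_2(4)$.
\end{itemize}
\end{remark}

We also use three standard consequences of connectedness.
\begin{enumerate}
\item[(C1)] If $A\le X_u$ and $B\le X_v$ are transitive on $\Gamma(u)$ and $\Gamma(v)$ respectively, then $\langle A,B\rangle$ is edge-transitive.
\item[(C2)] An element of $X_{uv}$ which centralises an edge-transitive subgroup is trivial.
\item[(C3)] If $1\ne g\in X$ fixes a vertex, then it fixes a vertex $w$ while acting non-trivially on $\Gamma(w)$. For any such $w$, quasiprimitivity makes $\langle g^{X_w}\rangle$ transitive on $\Gamma(w)$.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Let $b$ be the largest integer with $X_v^{[b]}\ne1$. We may assume that $b\ge3$, since otherwise $|X_v|$ is bounded in terms of $d$. By Remark~\ref{rem:known}, $X_v^{[2]}$ is a non-trivial $p$-group.

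We first show that $\log|X_v|$ is at most linear in $b$. Let $z\in\Z(X_v^{[2]})$ have order $p$. As $z\notin X_v^{[b+1]}$, it fixes a vertex within distance $b$ of $v$ and moves one of its neighbours. Conjugate this vertex to $u$ and to $v$, and apply Lemma~\ref{lem:gen} to $X_u$ and to $X_v$. By (C1), we obtain at most $2d-2$ conjugates $z_i$ of $z$ which generate an edge-transitive group. Here $z_i\in\Z(X_{w_i}^{[2]})$ for a vertex $w_i$ within distance $b$ of $u$ or $v$.

Let $S$ consist of $u$, $v$, a shortest path from $\{u,v\}$ to each $w_i$, and the balls of radius $2$ about the $w_i$. The pointwise stabiliser of $S$ centralises every $z_i$, so it is trivial by (C2). Since $S$ is connected, $|X_v|\le d^{|S|}$. Also $|S|\le2+(2d-2)(b+d^2)$, and so
\begin{equation}\label{eq:linear}
\log|X_v|\le c_1b
\end{equation}
with $c_1$ depending only on $d$.

Next we bound $b$. Let $G$ be a normal subgroup of $X$ which is minimal subject to $G_v\ne1$. By (C3), $G_w$ is transitive on $\Gamma(w)$ for every $w$. By (C1), $\langle G_u,G_v\rangle$ contains every $G_w$, so it is normal in $X$ and equals $G$. We claim that $G_v^{[b-1]}\ne1$. Otherwise, for $w\in\{u,v\}$,
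$$[X_v^{[b]},G_w]\le[X_w^{[b-1]},G_w]\le G_w^{[b-1]}=1.$$
Then $X_v^{[b]}$ centralises $G$, contrary to (C2).

Let $G/N$ be a chief factor of $X$. By minimality $N_v=1$, so $G_v$ embeds in $G/N$. If $G/N$ were abelian, every $G_w$ would induce a regular group on $\Gamma(w)$. Connectedness would then give $G_{uv}=1$, contrary to the claim. So $G/N$ is a power of a non-abelian simple group $T$, and there is an epimorphism $\pi\colon G\to T$ with $\pi(G_v^{[b-1]})\ne1$.

Let $v_2,\dots,v_{b-1}$ alternate between $u$ and $v$, ending with $v$, and put $R_j=\pi(G_{v_j}^{[j]})$. Then $R_2\ge\dots\ge R_{b-1}\ne1$ are $p$-groups, and $R_j$ is normalised by $\pi(G_{v_j})$. Since $T=\langle\pi(G_u),\pi(G_v)\rangle$ and $|T|\le|X|=n|X_v|$, Lemma~\ref{lem:chain} gives
$$b-2\le\delta\log(n|X_v|)+c(\delta)$$
for every $\delta>0$. Choosing $\delta$ with $c_1\delta=\varepsilon/(1+\varepsilon)$ and using \eqref{eq:linear} completes the proof.
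\end{proof}

The following lemma is the source of the number $2d-2$.

\begin{lemma}\label{lem:tuple}
Let $g\in X$ have prime order and fix a vertex. Then some tuple of at most $2d-2$ conjugates of $g$ generates an edge-transitive group $Y$ and has no obstruction.
\end{lemma}

\begin{proof}
By (C3), some conjugate of $g$ fixes $u$ and acts non-trivially on $\Gamma(u)$. In each of the four cases below, edge-transitivity follows from (C1).

\smallskip
\emph{Case 1: some element of $g^X\cap X_u$ induces a non-trivial permutation of $\Gamma(u)$ which is not a transposition, nor a double transposition with $d=4$.}
Take the list given by Lemma~\ref{lem:gen}(b), repeat the entries indexed by $J$, and append the $\tau$-conjugate of the resulting list. The length is at most $2d-2$, and $Y$ is the normal closure of the repeated entries. In an obstruction, $Y$ would therefore act trivially on $M$, which is impossible.

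\smallskip
\emph{Case 2: $d=4$ and some $g_1\in g^X\cap X_u$ induces a double transposition.}
By (C3), some $X_u$-conjugate $g_2$ of $g_1$ induces a different double transposition. Take $(g_1,g_1,g_2,g_1^\tau,g_1^\tau,g_2^\tau)$. In an obstruction, $g_1$ and $g_1^\tau$ act trivially on $V$. So do $g_2$ and $g_2^\tau$, by Lemma~\ref{lem:TL} with $m=1$. This is again impossible.

\smallskip
\emph{Case 3: some $g_1\in g^X\cap X_{uv}$ induces transpositions on both $\Gamma(u)$ and $\Gamma(v)$.}
Apply Lemma~\ref{lem:gen}(a) to $g_1$ in $X_u$ and in $X_v$, and concatenate the two lists. Then $g_1$ occurs twice and has normal closure $Y$, so we conclude as in Case 1.

\smallskip
\emph{Case 4: none of the above holds.}
Then $g$ is an involution, and the local group is $\Sym(d)$ because it has a transitive subgroup generated by transpositions. Moreover:
\begin{itemize}
\item[$(*)$] if $x\in g^X\cap X_u$ acts non-trivially on $\Gamma(u)$ and fixes $w\in\Gamma(u)$, then $x\in X_w^{[1]}$.
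\end{itemize}
Put $m=d-1$, and label $\Gamma(u)$ by $1,\dots,d$ so that $v$ has label $d$. Choose $X_u$-conjugate elements $g_1,\dots,g_m\in g^X\cap X_u$ with $g_i$ inducing $(i\ \,i+1)$, and put $h_i=g_i^\tau$. Our tuple is $(g_1,\dots,g_m,h_m,\dots,h_1)$. By $(*)$, we have $g_i\in X_v^{[1]}$ and $h_i\in X_u^{[1]}$ for $i<m$. Define
\begin{align*}
A&=\langle g_1,\dots,g_m\rangle,& A^*&=\langle A,h_1,\dots,h_{m-1}\rangle\le X_u,\\
B&=\langle h_1,\dots,h_m\rangle,& B^*&=\langle B,g_1,\dots,g_{m-1}\rangle\le X_v.
\end{align*}
We claim that:
\begin{enumerate}
\item[(i)] the $g_i$, and hence also the $h_i$, satisfy the Coxeter relations of $\Sym(d)$;
\item[(ii)] $g_i^B\subseteq A^*$ and $h_i^A\subseteq B^*$ for $i<m$.
\end{enumerate}

Suppose first that $X_{uv}^{[1]}=1$. By $(*)$, two elements of $g^X\cap X_u$ inducing the same transposition have their product in some $X_{uw}^{[1]}$, so they are equal. Thus $g_i^{g_j}=g_i$ for $|i-j|\ge2$ and $g_i^{g_j}=g_j^{g_i}$ for $|i-j|=1$, which is (i). Also $X_v^{[1]}$ acts faithfully on $\Gamma(u)\setminus\{v\}$, so it equals $\langle g_1,\dots,g_{m-1}\rangle$. It is normalised by $B$, and (ii) follows by symmetry.

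Now suppose that $X_{uv}^{[1]}\ne1$, and apply Remark~\ref{rem:known}. If $d=5$, then $X_v^{[1]}/O_2(X_v)$ has order dividing $3$. This is impossible, since $X_v^{[1]}$ induces $\Sym(4)$ on $\Gamma(u)\setminus\{v\}$. If $d=4$, then $(*)$ gives $g_1g_1^{g_3}\in X_{uv}^{[1]}\le O_3(X_u)$, so the images of $g_1$ and $g_3$ in $\GL_2(3)$ commute. The centraliser of a non-central involution of $\GL_2(3)$ is generated by that involution and the centre, and the centre acts trivially on $\Gamma(u)$. So $g_3$ cannot induce $(3\ 4)$, a contradiction.

Hence $d=3$, and $X_u\cong\Sym(4)$ or $\Sym(4)\times C_2$. The conjugate involutions $g_1,g_2$ project to non-commuting transpositions of $\Sym(4)$ and have the same central component, which gives (i). For $w\in\{u,v\}$, the group $X_w^{[1]}=O_2(X_w)$ is abelian, and $K_w=[X_w^{[1]},X_w]$ is a Klein four-group of index at most $2$ in it. The group $X_{uv}$ is a Sylow $2$-subgroup of $X_u$, so it is non-abelian. It is generated by $g_1$, $h_1$ and the abelian group $X_{uv}^{[1]}$, which centralises both. Therefore $1\ne[g_1,h_1]\in K_u\cap K_v$. Conjugating by elements of order $3$ gives $K_u\le A^*$ and $K_v\le B^*$.

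Conjugation by $\tau$ shows that $g_1\in K_v$ if and only if $h_1\in K_u$. If neither holds, then $A^*=X_u$ and $B^*=X_v$, and (ii) is clear. If both hold, then $g_1^B\subseteq K_v=\langle g_1,[g_1,h_1]\rangle\le A^*$, and similarly $h_1^A\subseteq B^*$. This proves the claim.

Let $(M,V,\beta)$ be an obstruction, and let $a_i=g_i-1$ and $b_i=h_i-1$ act on $M$. Expanding the relations in (i) gives
$$a_ia_j=a_ja_i\quad(|i-j|\ge2),\qquad a_ia_ja_i-a_i=a_ja_ia_j-a_j\quad(|i-j|=1).$$
Since $Ma_i\cap Ma_j=0$, both sides of each equation vanish. The same holds for the $b_i$.

For $i<m$, consider the $B$-invariant subspace $U=\sum_{y\in B}M(g_i^y-1)$. By (ii),
$$U\le[M,A^*]=\sum_{j\le m}Ma_j+\sum_{j<m}Mb_j,$$
and so $Ub_m\le U\cap Mb_m=0$. The $h_j$ are conjugate in $B$ by (i), so they all centralise $U$. Hence $a_ib_j=0$ for $i<m$ and all $j$. Similarly $b_ja_i=0$ for $j<m$ and all $i$. Passing to $V$ and taking adjoints with respect to $\beta$, we find that $a_ib_j=b_ja_i=0$ on $V$ unless $i=j=m$. By Lemma~\ref{lem:TL}, $Y$ acts trivially on $V$, a contradiction.
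\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Put $k=2d-2$ and assume that $\varepsilon<1$. We may assume that $g$ fixes a vertex and, after passing to a power, that it has prime order. By (C3), this order is at most $d$. Let $Y$ be as in Lemma~\ref{lem:tuple}. Then $|Y:Y'|\le d^k$, and $|Y|\ge n$ since $Y$ is edge-transitive. By Corollary~\ref{cor:class},
$$n^{1-\varepsilon}\le|Y|^{1-\varepsilon}\le c_2\,|g^X|^k.$$
Counting the pairs $(w,x)$ with $x\in g^X\cap X_w$ in two ways, and using Theorem~\ref{thm:stab}, we obtain
\begin{equation}\label{eq:fix}
|\Fix_{\V(\Gamma)}(g)|=\frac{n\,|g^X\cap X_v|}{|g^X|}\le\frac{n\,|X_v|}{|g^X|}\le c_3\,n^{1-\frac1k+2\varepsilon}.
\end{equation}
The constants depend only on $d$ and $\varepsilon$, and $\varepsilon$ is arbitrary.
\end{proof}

\section{Graphs of large fixity}

Our examples are quotients of trees; see \cite{Serre} for the facts in this paragraph. Let $W=H*_CH_1$ be an amalgam of finite groups with $|H:C|=d$ and $|H_1:C|=2$, such that no non-trivial subgroup of $C$ is normal in both factors. Then $W$ is residually finite, and it acts faithfully and arc-transitively on the $d$-valent tree $\cT$ with vertex-stabiliser $H$. Call a normal subgroup $K$ of finite index \emph{deep} if its non-trivial elements move every vertex a distance of at least $3$. Deep subgroups exist by residual finiteness. If $K$ is deep, then $\cT/K$ is a finite simple $d$-valent graph with fundamental group $K$, and $(\cT/K,W/K)$ is a pair with the same vertex-stabiliser and local group as $(\cT,W)$.

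Covers with nilpotent covering groups were used in \cite{PSV} to count arc-transitive graphs. Here we arrange that almost all of the covering group is a module on which an involution acts as a reflection in dimension $2d-2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In view of Theorem~\ref{thm:upper}, it remains to prove the lower bound using $3$-arc-transitive locally-$\Sym(d)$ pairs. Put $k=2d-2$. Let
$$H=\langle s_1,\dots,s_{d-1}\rangle\times\langle s_{d+1},\dots,s_k\rangle=\Sym(d)\times\Sym(d-1),$$
with the usual Coxeter generators. Let $C\cong\Sym(d-1)\times\Sym(d-1)$ be generated by all of these except $s_{d-1}$, and let an involution $\tau$ act on $C$ by $s_i^\tau=s_{k+1-i}$. Put $W=H*_C(C\rtimes\langle\tau\rangle)$ and $s_d=s_{d-1}^\tau$. The core of $C$ in $H$ is the second direct factor, which meets its $\tau$-conjugate trivially. So $W$ acts faithfully on $\cT$, with local group $\Sym(d)$. It is $3$-arc-transitive, because $C$ induces $\Sym(d-1)\times\Sym(d-1)$ on the remaining neighbours of the two ends of an edge.

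\smallskip
\emph{The module.}
Fix $m\ge1$, and let $U$ be the free module over $\FF_3[t]/(t^m)$ with basis $e_1,\dots,e_k$. Give it the symmetric bilinear form with
$$(e_i,e_i)=2,\qquad(e_i,e_{i+1})=-1\ \ (i\ne d-1),\qquad(e_{d-1},e_d)=-t,$$
and $(e_i,e_j)=0$ for $|i-j|\ge2$. Let $s_i$ act as the reflection $x\mapsto x-(x,e_i)e_i$, and let $\tau$ act as the isometry $e_i\mapsto e_{k+1-i}$. The defining relations of $W$ hold, so $U$ is an $\FF_3W$-module.

A submodule containing $t^je_i$ for one $i$ contains it for all $i$, and then it contains $t^je_{d-1}(s_d-1)=t^{j+1}e_d$. Hence $U$ is a cyclic $\FF_3W$-module, generated by $e_1$. The image of $s_1-1$ consists of multiples of $e_1$, so
\begin{equation}\label{eq:U}
|U|=3^{km},\qquad|\C_U(s_1)|\ge3^{(k-1)m}.
\end{equation}

\smallskip
\emph{The first cover.}
Choose a deep subgroup $F$ acting trivially on $U$, and put $Q=W/F$ and $\Delta=\cT/F$. Counting the vertices and edges of $\Delta$ shows that $F$ is free of rank
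$$\rho=1+\theta|Q|,\qquad\text{where }\theta=\frac{d-2}{2|H|}\text{ depends only on }d.$$
No non-trivial element of $Q$ acts as a scalar on $F/F'\cong H_1(\Delta;\mathbb Z)$. Indeed, an element acting as a scalar preserves every cycle of $\Delta$. As $\Delta$ is $3$-edge-connected \cite[Lemma 3.3.3]{GR}, for any two edges there is a cycle through the first which avoids the second. So the element fixes every edge, and hence every vertex.

Let $\ell>3$ be a prime, and put $R=F'F^\ell$ and $O=F/R\cong\FF_\ell^\rho$. If $\ell$ is large, no non-trivial element of $Q$ acts as a scalar on $O$. Such an element then has at most $\rho$ eigenspaces on the dual of $O$, all proper, so it fixes a proportion at most $\rho/\ell$ of the hyperplanes of $O$. Hence, for all large $\ell$, at least half of the hyperplanes have trivial stabiliser in $Q$. Call these hyperplanes \emph{regular}.

\smallskip
\emph{The second cover.}
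The group $R$ is free of rank $D=1+(\rho-1)\ell^\rho$. Put $R_1=R'R^3$, $R_2=[R',R]R^3$ and $V=R/R_1$. Commutation gives an isomorphism of $W$-modules $\bigwedge^2V\cong R_1/R_2$. Since $3\nmid|O|$, Gasch\"utz's theorem on relation modules \cite{Gas} gives
$$V\cong\FF_3\oplus(\FF_3O)^{\rho-1}\quad\text{as an $O$-module.}$$
Thus $V=\C_V(O)\oplus\bigoplus_PV_P$, where $P$ runs over the hyperplanes of $O$ and $V_P=[\C_V(P),O]$. The group $W$ permutes the $V_P$ as it permutes the hyperplanes.

Over the algebraic closure of $\FF_3$, the module $V_P$ is the sum of $\ell-1$ eigenspaces of dimension $\rho-1$, one for each non-trivial character of $O/P$. Pairing each character with its inverse, we see that the largest quotient $B_P$ of $\bigwedge^2V_P$ on which $O$ acts trivially has dimension $(\ell-1)(\rho-1)^2/2$.

Now $\bigwedge^2V$ maps $W$-equivariantly onto the direct sum of the $B_P$ with $P$ regular. This sum is an $\FF_3Q$-module whose summands are permuted semiregularly by $Q$. It is therefore free, of rank at least
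$$\frac1{|Q|}\cdot\frac{\ell^\rho-1}{2(\ell-1)}\cdot\frac{(\ell-1)(\rho-1)^2}2=\frac{\theta(\rho-1)(\ell^\rho-1)}4\ge\frac{\theta D}8.$$
Put $f=\lceil\theta D/8\rceil$. Since $U$ is a cyclic $\FF_3Q$-module, this free module maps onto $U^f$. So $W$ has a normal subgroup $K$ with $R_2\le K\le R_1$ and $R_1/K\cong U^f$ as $W$-modules. It has finite index and lies in $F$, so it is deep. Thus $(\Gamma,X)=(\cT/K,W/K)$ is a $3$-arc-transitive locally-$\Sym(d)$ pair.

\smallskip
\emph{Counting.}
The graph $\cT/R$ has $2(D-1)/(d-2)\le3^D$ vertices, and $|R:K|=3^{D+kmf}$. Hence
$$|\V(\Gamma)|\le3^{2D+kmf}\le n_\ell:=3^{(km+16/\theta)f}.$$
The non-trivial automorphism $s_1$ fixes a vertex, and so it fixes the orbit of that vertex under $\C_{R_1/K}(s_1)$ pointwise. As $R_1/K$ is semiregular, \eqref{eq:U} gives
$$|\Fix_{\V(\Gamma)}(s_1)|\ge3^{(k-1)mf}=n_\ell^{\gamma_m},\qquad\text{where }\gamma_m=\frac{(k-1)m}{km+16/\theta}.$$
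Keep $m$ and $F$ fixed. The ratio of consecutive primes $\ell<\ell'$ tends to $1$, and hence so does $\log n_{\ell'}/\log n_\ell$. For every large $n$ we therefore have a pair with at most $n$ vertices and fixity at least $n^{\gamma_m-o(1)}$. Finally, $\gamma_m\to1-1/k$ as $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
If $L$ is quasiprimitive, apply Theorem~\ref{thm:upper}. Otherwise let $N\ne1$ be an intransitive normal subgroup of $L$, and let $C$ be a point-stabiliser. Put $W=L*_C(C\times C_2)$ and fix a deep subgroup $F$ of $W$.

The image $\bar C$ of $C$ in $L/N$ is a proper subgroup, so the quotient $(L/N)*_{\bar C}(\bar C\times C_2)$ of $W$ is infinite and residually finite. Hence $W$ has normal subgroups $K\ge N$ of arbitrarily large finite index. The groups $X=W/(F\cap K)$ give arbitrarily large locally-$L$ pairs. Under the embedding $X\le W/F\times W/K$, an element $1\ne g\in N$ has trivial second coordinate, so $|g^X|\le|W:F|$. The equality in \eqref{eq:fix} holds in every transitive group, and shows that $g$ fixes a proportion at least $1/|W:F|$ of the vertices.
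\end{proof}

\end{document}
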